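\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{expl}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ex}{\operatorname{ex}}

\title{Optimal cell decompositions and cuttings over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Given $N$ polynomials of bounded degree in $m$ variables over a local field, we partition the ambient space into $O(N^m)$ pieces of bounded description complexity on which all of the polynomials have constant sign. Over the reals this solves the decomposition problem for arrangements of algebraic surfaces, for which the previous bound was $O(N^{2m-4+\varepsilon})$ when $m\geq 4$. We deduce $1/r$-cuttings of the optimal size $O(r^m)$ over every local field, and the optimal bound $m$ on the VC-density of $p$-adic semialgebraic families with $m$ parameters. The proofs combine an approximate form of the strong Carath\'eodory property of non-archimedean convex sets with a dimension count for polynomials.
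\end{abstract}
\maketitle

\section{Introduction}

Chernikov and Mennen \cite{CM} showed that convex subsets of $K^m$, for a valued field $K$, have breadth $m$, dual VC-dimension $m$ and fractional Helly number at most $m+1$. Their motivation was the analogy between the combinatorics of convex and of semialgebraic sets, over the reals and over the $p$-adics. In the semialgebraic setting, a basic quantitative question has remained open over both fields: into how many simple pieces must the space be cut in order to control the signs of $N$ polynomials?

Over $\mathbb{R}$, a family of $N$ polynomials of bounded degree in $m$ variables realizes $O(N^m)$ sign patterns \cite{War}. The set on which a given pattern holds can be complicated, whereas random sampling and divide-and-conquer arguments need pieces of \emph{bounded description complexity}. The \emph{decomposition problem} asks whether $O(N^{m+\varepsilon})$ such pieces always suffice (see \cite{AM,AMS}). Chazelle, Edelsbrunner, Guibas and Sharir \cite{CEGS} obtained $O(N^{2m-3+\varepsilon})$ for $m\geq3$, and Koltun \cite{Kol} improved this to $O(N^{2m-4+\varepsilon})$ for $m\geq4$. These are the best general bounds known to us. Polynomial partitioning circumvents the problem in many applications \cite{AMS}, but the complexity of its cells grows with the size of the partition.

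Over $\mathbb{Q}_p$ the role of signs is played by cosets of $k$th powers, and even the number of sign patterns was not determined. Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko \cite{ADHMS} bounded the exponent, that is the VC-density, by $2m-1$, leaving open whether it is $m$. Basu and Patel \cite{BP} obtained the exponent $m$ over algebraically closed valued fields. For $p$-adic decompositions into pieces of bounded complexity, Anderson \cite{And} obtained the exponent $3m-2$.

In this paper we answer both questions by a single argument. We prove that, \emph{over any local field, $O(N^m)$ pieces of bounded complexity suffice}. This is optimal up to the constant.

The starting point is the following property from \cite[Corollary 2.9]{CM}: the non-archimedean convex hull of a finite set is already the hull of boundedly many of its points. This fails over $\mathbb{R}$, but a trace of it survives. As in Auerbach's lemma, a basis of maximal determinant expresses all the other vectors with coefficients of absolute value at most $1$. After linearizing the polynomials, as in \cite{AM}, we use such a basis to surround each point by a box of bounded complexity on which no sign changes. To count boxes, we attach to each of them a polynomial of degree $O(N)$ which, suitably normalized, is concentrated near that box. These polynomials turn out to be linearly independent. This step develops the argument of R\'onyai, Babai and Ganapathy for zero patterns \cite{RBG}, together with the familiar device of raising the entries of a matrix to a power to make it diagonally dominant (see \cite{Alo}).

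The paper is organized as follows. Section \ref{sec:prelim} fixes the notions of sign and complexity. In Section \ref{sec:frames} we construct the boxes and show that they behave like balls in a doubling metric space. In Section \ref{sec:decomp} we count them and prove the decomposition theorem (Theorem \ref{thm:main}, and Corollary \ref{cor:real} over $\mathbb{R}$). In Section \ref{sec:comb} we deduce an optimal cutting lemma (Theorem \ref{thm:cutting}), the optimal VC-density bound and fractional Helly theorem for $p$-adic semialgebraic families (Theorem \ref{thm:vc} and Corollary \ref{cor:helly}), and the Szemer\'edi--Trotter bound over all local fields (Corollary \ref{cor:st}). Section \ref{sec:final} discusses related constructions and some questions.

\section{Preliminaries on signs and arrangements}\label{sec:prelim}

\noindent\textbf{Notation.} We write $[N]=\{1,\ldots,N\}$. By $F$ we denote a local field: $\mathbb{R}$, $\mathbb{C}$, a finite extension of $\mathbb{Q}_p$, or $\mathbb{F}_q((t))$. It carries its usual absolute value $|\cdot|$, and $\|\cdot\|$ is the maximum norm on $F^s$. We fix an open subgroup $H\leq F^\times$ of finite index, and $\epsilon\in(0,\frac12]$ such that $|u-1|\leq\epsilon$ implies $u\in H$.

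Local compactness enters through the following fact, which is obtained by comparing Haar measures of balls.

\begin{fact}\label{fac:pack}
There is a constant $c_F$ such that, for $0<\xi\leq R$, any subset of $\{t\in F^s:\|t\|\leq R\}$ with pairwise distances greater than $\xi$ has at most $(c_FR/\xi)^{2s}$ elements.
\end{fact}

\begin{defn}
\begin{enumerate}
\item The \emph{sign} of $a\in F$ is $\sgn(a):=aH$. There are finitely many signs, one of which is $\sgn(0)=\{0\}$.
\item An $F$-valued function $f$ \emph{crosses} a set $\Delta$ if $\sgn f$ is not constant on $\Delta$.
\item A subset of $F^m$ is \emph{$(c,D)$-simple} if it is a Boolean combination of at most $c$ sets of the form $\{x:g(x)\in aH\}$ or $\{x:|g(x)|\leq|h(x)|\}$, where $a\in F$ and $g,h$ are polynomials of degree at most $D$.
\end{enumerate}
\end{defn}

\begin{expl}\label{ex:signs}
\begin{enumerate}
\item For $F=\mathbb{R}$ and $H=\mathbb{R}_{>0}$ we get the usual sign. As $|g|\leq|h|$ is equivalent to $(h-g)(h+g)\geq0$, a $(c,D)$-simple set is determined by the signs of at most $2c$ polynomials of degree at most $D$.
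\item If $F$ is a finite extension of $\mathbb{Q}_p$, we can take $H$ to be the group of non-zero $k$th powers, for any $k\geq1$.
\item If $H=F^\times$, then $f$ crosses $\Delta$ when it vanishes on part, but not all, of $\Delta$.
\end{enumerate}
\end{expl}

Most of the work takes place in a vector space $V=F^n$. Until Theorem \ref{thm:main}, \emph{constants depend only on $F$, $H$ and $n$}. An \emph{arrangement} is a family $(\ell_j)_{j\in[N]}$ of linear forms spanning $V^*$. For $z\in V\setminus\{0\}$ put
\[
E_z:=\{j:\ell_j(z)\neq0\},\qquad L_z:=\bigcap_{j\notin E_z}\ker\ell_j .
\]
The \emph{stratum} of $z$ is the set $\{y:E_y=E_z\}\subseteq L_z$.

Fix a stratum, with associated $E$ and $L$, and let $e=\dim L$, so that $1\leq e\leq n$. The forms indexed by $E$ span $L^*$. Fix a basis of $L$ in which to compute determinants. For an ordered tuple $J\in E^e$ and $y$ in the stratum, let
\[
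\omega_J(y):=\frac{\det\big((\ell_j|_L)_{j\in J}\big)}{\prod_{j\in J}\ell_j(y)},\qquad G(y):=\max_{J\in E^e}|\omega_J(y)|>0 .
\]
Suppose that $I\in E^e$ indexes a basis of $L^*$; we also write $I$ for the set of its entries. For $j\in E$, write $\ell_j=\sum_{a\in I}c_{ja}\ell_a$ on $L$, and put
\[
\beta_{ja}(y):=\frac{c_{ja}\ell_a(y)}{\ell_j(y)} .
\]
Let $I[a\to j]$ be the tuple obtained from $I$ by replacing $a$ with $j$. By the multiplicativity of determinants, on the stratum we have
\begin{equation}\label{eq:cramer}
\sum_{a\in I}\beta_{ja}=1,\qquad
\frac{\omega_J}{\omega_I}=\det(\beta_{ja})_{j\in J,\,a\in I},\qquad
\frac{\omega_{I[a\to j]}}{\omega_I}=\beta_{ja}.
\end{equation}

\section{Frames and boxes}\label{sec:frames}

In this section we fix an arrangement, and show that near any point all of its forms are controlled by boundedly many of them.

\begin{defn}\label{def:frame}
Let $z\in V\setminus\{0\}$, $E=E_z$ and $L=L_z$. A \emph{frame} at $z$ consists of:
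\begin{enumerate}
\item a tuple $I\in E^e$ with $|\omega_I(z)|=G(z)$;
\item a map $\alpha:E\to I$ with $|\beta_{j\alpha(j)}(z)|=\max_{a\in I}|\beta_{ja}(z)|$ for all $j\in E$;
\item for each ordered pair of distinct $a,b\in I$, an index $j(a,b)$ maximizing $|c_{jb}/c_{ja}|$ among all $j\in\alpha^{-1}(a)$.
\end{enumerate}
A \emph{framed point} is a point together with a frame at it.
\end{defn}

Frames exist, since $c_{j\alpha(j)}\neq0$ and $\alpha(a)=a$ for $a\in I$. By \eqref{eq:cramer}, every frame satisfies
\begin{equation}\label{eq:atz}
|\beta_{ja}(z)|\leq1,\qquad |\beta_{j\alpha(j)}(z)|\geq1/n\qquad(j\in E,\ a\in I).
\end{equation}

\begin{remark}
For non-archimedean $F$, the conditions $|\beta_{ja}(z)|\leq1$ and $\sum_a\beta_{ja}(z)=1$ say that all the normalized forms $\ell_j/\ell_j(z)\in L^*$ lie in the convex hull, in the sense of \cite{CM}, of those indexed by $I$. This is the strong Carath\'eodory property mentioned in the introduction.
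\end{remark}

Let $z$ be a framed point. For $y\in L$ with $\ell_a(y)\neq0$ for all $a\in I$, define the \emph{coordinates} $t(y)=(t_{ab}(y))_{a\neq b}\in F^{e(e-1)}$ by
\[
t_{ab}(y):=\frac{c_{jb}\,\ell_b(y)}{c_{ja}\,\ell_a(y)},\qquad\text{where } j=j(a,b).
\]
Note that $\|t(z)\|\leq1$. Now let $j\in E$ be arbitrary and $a=\alpha(j)$. By Definition \ref{def:frame}(3), for each $b\neq a$ there is $\lambda_{jb}\in F$ with $|\lambda_{jb}|\leq1$ such that $c_{jb}\ell_b/(c_{ja}\ell_a)=\lambda_{jb}t_{ab}$. Put $q_{ja}:=1$, put $q_{jb}:=\lambda_{jb}t_{ab}$ for $b\neq a$, and let $u_j:=\sum_{b\in I}q_{jb}$. Then
\begin{equation}\label{eq:prep}
\ell_j=c_{ja}\,\ell_a\,u_j,\qquad\text{and}\qquad \beta_{jb}=q_{jb}/u_j\ \text{ on the stratum}.
\end{equation}
The point is that every $q_{jb}$ is a $1$-Lipschitz function, and every $u_j$ an $n$-Lipschitz function, of the same $e(e-1)$ coordinates.

\begin{defn}
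Let $z$ be a framed point.
\begin{enumerate}
\item For $\xi>0$, the \emph{box} $B_\xi(z)$ is the set of all $y\in L$ such that $\sgn\ell_a(y)=\sgn\ell_a(z)$ for all $a\in I$ and $\|t(y)-t(z)\|\leq\xi$.
\item Let $S_z$ be the list of the $e(e-1)+1$ tuples $I$ and $I[a\to j(a,b)]$, $a\neq b$. For $y$ in the stratum of $z$, put
\[
\Pi_z(y):=\prod_{J\in S_z}\frac{|\omega_J(y)|}{G(y)}\in[0,1].
\]
\end{enumerate}
\end{defn}

Clearing denominators, we see that every box is $(O(1),1)$-simple. (If $F$ is non-archimedean, we may round $\xi$ down to an element of $|F^\times|$.) Put $\eta_0:=\epsilon/n$.

\begin{lemma}\label{lem:box}
There is a constant $\theta_0\in(0,1]$ such that the following holds for every framed point $z$ and every $y\in B_{\eta_0}(z)$. We have $\sgn\ell_j(y)=\sgn\ell_j(z)$ for all $j\in[N]$, and $\Pi_z(y)\geq\theta_0$.
\end{lemma}

\begin{proof}
The forms with $j\notin E$ vanish on $L$. Let $j\in E$. By \eqref{eq:atz} and \eqref{eq:prep} we have $|u_j(z)|\geq1$, while $|u_j(y)-u_j(z)|\leq n\eta_0=\epsilon$. Hence $u_j(y)/u_j(z)\in H$, and the claim about signs follows from \eqref{eq:prep}. In particular, $y$ lies in the stratum of $z$.

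Moreover $|q_{jb}(y)|\leq2$ and $\frac12\leq|u_j(y)|\leq2n$. So $|\beta_{jb}(y)|\leq4$ and $|\beta_{j\alpha(j)}(y)|\geq\frac1{2n}$. By \eqref{eq:cramer}, we get $G(y)\leq n!\,4^n|\omega_I(y)|$, and $|\omega_J(y)|\geq\frac1{2n}|\omega_I(y)|$ for every $J\in S_z$. We can thus take $\theta_0=(2n\cdot n!\,4^n)^{-n^2}$.
\end{proof}

The next lemma is a converse: wherever $\Pi_z$ is not small, the coordinates of $z$ are bounded and control the boxes of all other frames.

\begin{lemma}\label{lem:stable}
There is a constant $\kappa\in(0,\frac12]$ with the following property. Let $z$ be a framed point with basis $I$ and coordinates $t$. Let $y$ be a framed point in the stratum of $z$ with $\Pi_z(y)\geq\theta>0$.
\begin{enumerate}
\item We have $\|t(y)\|\leq\theta^{-2}$.
\item Let $0<\xi\leq\eta_0$. If $y'\in L$ satisfies $\sgn\ell_a(y')=\sgn\ell_a(y)$ for all $a\in I$ and $\|t(y')-t(y)\|\leq\kappa\theta^{n+1}\xi$, then $y'\in B_\xi(y)$.
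\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\omega_J(y)|\geq\theta G(y)$ for all $J\in S_z$. Taking $J=I$ and using \eqref{eq:cramer} and \eqref{eq:prep}, we obtain
\begin{equation}\label{eq:aty}
|\beta_{jb}(y)|\leq\theta^{-1},\qquad |u_j(y)|\geq\theta\qquad(j\in E,\ b\in I).
\end{equation}

(1) Let $j=j(a,b)$. Taking $J=I[a\to j]$ gives $|\beta_{ja}(y)|\geq\theta$. Hence $|t_{ab}(y)|=|\beta_{jb}(y)/\beta_{ja}(y)|\leq\theta^{-2}$.

(2) Let $\delta:=\kappa\theta^{n+1}\xi$. For $j\in E$ we have
\[
|u_j(y')-u_j(y)|\leq n\delta\leq\epsilon\theta\leq\epsilon|u_j(y)|.
\]
So $u_j(y')/u_j(y)\in H$ and $|u_j(y')|\geq\theta/2$. By \eqref{eq:prep}, every form has the same sign at $y'$ as at $y$. In particular, $y'$ lies in the stratum. Next, by \eqref{eq:aty},
\begin{align*}
|\beta_{jb}(y')-\beta_{jb}(y)|&\leq\frac{|q_{jb}(y')-q_{jb}(y)|+|\beta_{jb}(y)|\,|u_j(y')-u_j(y)|}{|u_j(y')|}\\
&\leq4n\delta\theta^{-2}\leq1 .
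\end{align*}
Thus all the $\beta_{jb}$ are bounded by $2/\theta$ at both points. Consider the minors $\mu_J:=\omega_J/\omega_I=\det(\beta_{jb})_{j\in J,\,b\in I}$. Expanding the determinants, we get a constant $C$ such that, for all $J\in E^e$,
\begin{equation}\label{eq:minors}
|\mu_J(y')-\mu_J(y)|\leq C\delta\theta^{-n-1}=C\kappa\xi .
\end{equation}

Let $I'$ and $t'$ be the basis and the coordinates of the frame at $y$. Given distinct $a,b\in I'$, let $j$ be the index chosen for $(a,b)$ in that frame. By \eqref{eq:cramer} applied to $I'$, on the stratum we have
\[
t'_{ab}=\mu_{I'[b\to j]}\big/\mu_{I'[a\to j]} .
\]
At $y$ this ratio has absolute value at most $1$. Its denominator has absolute value at least $|\mu_{I'}(y)|/n\geq1/n$, by \eqref{eq:atz} and the maximality of $I'$. If $\kappa$ is small enough, then \eqref{eq:minors} shows that the denominator at $y'$ has absolute value at least $\frac1{2n}$, and that
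\[
|t'_{ab}(y')-t'_{ab}(y)|\leq2n\cdot2C\kappa\xi\leq\xi .
\]
Hence $y'\in B_\xi(y)$.
\end{proof}

Put $K:=2/(\kappa\theta_0^{\,n+1})$.

\begin{cor}\label{cor:engulf}
If $y,z$ are framed points, $K\xi\leq\eta_0$ and $y\in B_\xi(z)$, then $B_\xi(z)\subseteq B_{K\xi}(y)$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:box} we have $\Pi_z(y)\geq\theta_0$. Any $y'\in B_\xi(z)$ has the same signs as $y$, and $\|t(y')-t(y)\|\leq2\xi=\kappa\theta_0^{\,n+1}K\xi$. Now apply Lemma \ref{lem:stable}(2).
\end{proof}

From now on we fix the constant $\eta:=\eta_0/K^3$.

\begin{defn}
A finite sequence $z_1,\ldots,z_M$ of framed points is \emph{sparse} if $z_j\notin B_\eta(z_i)$ whenever $i<j$.
\end{defn}

\begin{cor}\label{cor:pack}
There are constants $C_0,A$ such that the following holds for every sparse sequence $Z$, every framed point $z$ and every $\theta\in(0,1]$. At most $C_0\theta^{-A}$ members $y$ of $Z$ lie in the stratum of $z$ and satisfy $\Pi_z(y)\geq\theta$. In particular, $B_{\eta_0}(z)$ contains $O(1)$ members of $Z$.
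\end{cor}

\begin{proof}
Divide these members into $O(1)$ classes according to the signs of the $\ell_a$, $a\in I$. By Lemma \ref{lem:stable}(1), their coordinates in the frame of $z$ have norm at most $\theta^{-2}$. Within a class, these coordinates are at pairwise distance greater than $\kappa\theta^{n+1}\eta$. Indeed, otherwise Lemma \ref{lem:stable}(2) would put the later of two members in the $\eta$-box of the earlier one. The bound now follows from Fact \ref{fac:pack}, and the last assertion from Lemma \ref{lem:box}.
\end{proof}

\section{Decompositions of optimal size}\label{sec:decomp}

For $X\subseteq V$, let $h_X(s)$ be the dimension of the $F$-vector space of functions on $X$ given by polynomials of degree at most $s$. The following theorem is the heart of the paper.

\begin{theorem}\label{thm:count}
There is a constant $C$ such that, for every arrangement of $N$ forms and every $X\subseteq V\setminus\{0\}$, every sparse sequence in $X$ has length at most $C\,h_X(CN)$.
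\end{theorem}

\begin{proof}
Let $Z$ be a sparse sequence in $X$. For distinct $z,y\in Z$, draw an arrow from $z$ to $y$ if they lie in the same stratum and $\Pi_z(y)\geq\theta_0/2$. By Corollary \ref{cor:pack}, the out-degrees are bounded by a constant. So there is a set $Z'\subseteq Z$ spanning no arrows, with $|Z|=O(|Z'|)$.

Let $z\in Z'$, and let $Z'_z$ be the set of members of $Z'$ in the stratum of $z$. We group the $y\in Z'_z\setminus\{z\}$ with $\Pi_z(y)>0$ according to the integer $i\geq1$ with $2^{-i-1}\theta_0\leq\Pi_z(y)<2^{-i}\theta_0$. For a sufficiently large constant integer $k$, Corollary \ref{cor:pack} and Lemma \ref{lem:box} give
\begin{equation}\label{eq:dominant}
\sum_{y\in Z'_z\setminus\{z\}}\Pi_z(y)^k\leq\sum_{i\geq1}C_0\Big(\frac{2^{i+1}}{\theta_0}\Big)^{A}\big(2^{-i}\theta_0\big)^k<\theta_0^{\,k}\leq\Pi_z(z)^k .
\end{equation}

Put $P_z:=\prod_{j\in E_z}\ell_j$. The entries of each $J\in S_z$ are distinct, so $P_z\omega_J$ is a constant multiple of $\prod_{j\in E_z\setminus J}\ell_j$. We regard it as a polynomial on all of $V$. Then
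\[
Q_z:=P_z\prod_{J\in S_z}(P_z\,\omega_J)^k
\]
is a polynomial of degree at most $(1+kn^2)N$. We claim that the matrix $\big(Q_z(y)\big)_{z,y\in Z'}$ is invertible.

Because of the first factor, $Q_z(y)=0$ unless $E_z\subseteq E_y$. So the matrix is block triangular, with one diagonal block for each stratum. Within one stratum, $P=P_z$ and the length $s$ of the list $S_z$ do not depend on $z$. Therefore
\[
|Q_z(y)|=\Pi_z(y)^k\,w(y),\qquad\text{where } w(y):=|P(y)|^{1+sk}\,G(y)^{sk}>0 .
\]
Suppose that a non-zero vector $(x_y)$ satisfies $\sum_yQ_z(y)x_y=0$ for all $z$ in this block. Choose $z$ maximizing $w(z)|x_z|$. The equation indexed by $z$ and the triangle inequality give $\Pi_z(z)^k\leq\sum_{y\neq z}\Pi_z(y)^k$, contradicting \eqref{eq:dominant}. Hence every diagonal block is invertible, which proves the claim.

The functions $Q_z|_X$, $z\in Z'$, are thus linearly independent, and we conclude that $|Z'|\leq h_X\big((1+kn^2)N\big)$.
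\end{proof}

In particular, every sparse sequence in $X$ extends to a maximal one, and the $\eta$-boxes of a maximal sequence cover $X$. They can be made disjoint without losing simplicity.

\begin{prop}\label{prop:disjoint}
Let $z_1,\ldots,z_M$ be a maximal sparse sequence in $X\subseteq V\setminus\{0\}$. The sets
\[
\Delta_i:=B_\eta(z_i)\setminus\bigcup_{j<i}B_\eta(z_j)
\]
are pairwise disjoint, cover $X$, and are $(O(1),1)$-simple. No form of the arrangement crosses any of them.
\end{prop}

\begin{proof}
In view of Lemma \ref{lem:box}, only simplicity needs proof. It suffices to show that each of the boxes meets $O(1)$ of the others. Suppose that $y\in B_\eta(z_i)\cap B_\eta(z_j)$, and choose a frame at $y$. By Corollary \ref{cor:engulf}, both $z_i$ and $z_j$ lie in $B_{K\eta}(y)$. Applying it again, $B_{K\eta}(y)\subseteq B_{K^2\eta}(z_i)$. So $z_j\in B_{\eta_0}(z_i)$, and by Corollary \ref{cor:pack} there are $O(1)$ such $j$ for each $i$.
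\end{proof}

For the rest of the paper, constants depend on $F$, $H$, $m$ and $D$.

\begin{theorem}\label{thm:main}
For all $m,D\geq1$ there is $c=c(F,H,m,D)$ such that the following holds. Given $N\geq1$ polynomials $f_1,\ldots,f_N\in F[x_1,\ldots,x_m]$ of degree at most $D$, there is a partition of $F^m$ into at most $cN^m$ sets, each of which is $(c,D)$-simple and is crossed by none of the $f_j$.
\end{theorem}

\begin{proof}
Let $n=\binom{m+D}{m}$, and let $\phi:F^m\to V=F^n$ list all the monomials of degree at most $D$. Then $X:=\phi(F^m)$ does not contain $0$, and $h_X(s)\leq\binom{sD+m}{m}$. Write $f_j=\ell_j\circ\phi$ with $\ell_j$ linear. The $\ell_j$ together with the $n$ coordinate forms are an arrangement. By Theorem \ref{thm:count}, a maximal sparse sequence in $X$ has length $O(N^m)$. Take the non-empty preimages under $\phi$ of the sets from Proposition \ref{prop:disjoint}.
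\end{proof}

Over the reals we can put the pieces in the customary form.

\begin{cor}\label{cor:real}
For any $N$ real polynomials of degree at most $D$ in $m$ variables, $\mathbb{R}^m$ can be partitioned into $O_{m,D}(N^m)$ semialgebraic cells on which all of these polynomials have constant sign. Each cell is homeomorphic to an open cube of some dimension, and is defined by $O_{m,D}(1)$ polynomials of degree $O_{m,D}(1)$.
\end{cor}

\begin{proof}
By Example \ref{ex:signs}(1), each set from Theorem \ref{thm:main} is defined by boundedly many polynomials of bounded degree. Subdivide each set separately, using a cylindrical algebraic decomposition for its defining polynomials (see \cite[Chapter 5]{BPR}).
\end{proof}

\begin{remark}\label{rem:sharp}
The exponent is optimal over every $F$. Take $A\subseteq F$ of size $\lfloor N/m\rfloor$ and the polynomials $x_i-a$ for $i\in[m]$, $a\in A$. The points of $A^m$ have pairwise distinct sign patterns.
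\end{remark}

\section{Combinatorial properties of semialgebraic sets}\label{sec:comb}

We begin with cuttings. For real hyperplanes, cuttings of size $O(r^m)$ are due to Chazelle and Friedman \cite{CF}, building on the random sampling method of Clarkson and Shor \cite{CS}. We follow their scheme of two rounds of sampling. Its usual analysis needs a canonical decomposition determined by a local rule, whereas ours is chosen greedily. Corollary \ref{cor:engulf} will serve as a substitute.

Let $f_1,\ldots,f_N$, $\phi$, $X$ and $\ell_j$ be as in the proof of Theorem \ref{thm:main}. For $R\subseteq[N]$, let $\mathcal{L}(R)$ be the arrangement consisting of the $\ell_j$, $j\in R$, and the coordinate forms. For each $R$, fix a maximal sparse sequence $Z(R)$ in $X$ with respect to $\mathcal{L}(R)$. By Theorem \ref{thm:count}, $|Z(R)|=O\big((|R|+1)^m\big)$. Given $1\leq r\leq N$, define the \emph{excess} of $z\in Z(R)$ as
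\[
\ex(z):=\frac rN\,\big|\{j\in[N]:\ell_j\text{ crosses }B_\eta(z)\}\big| .
\]

\begin{lemma}\label{lem:decay}
Let $R',R''\subseteq[N]$ be independent random sets, each containing every index independently with probability $r/N$, and let $R=R'\cup R''$. There is a constant $C_1$ such that, for all $\tau\geq0$,
\[
\mathbb{E}\,\big|\{z\in Z(R):\ex(z)\geq\tau\}\big|\leq C_1r^me^{-\tau}.
\]
\end{lemma}

\begin{proof}
The \emph{support} of $z\in Z(R)$ consists of the forms indexed by $I$ and by the $j(a,b)$ in its frame, together with a fixed set of at most $n$ forms from $\mathcal{L}(R)$ cutting out $L_z$. It has at most $2n^2$ elements. Call $z$ \emph{retained} if its support is contained in $\mathcal{L}(R')$. Conditionally on $R$, the elements of $R$ belong to $R'$ independently, each with probability at least $\frac12$. So each $z$ is retained with conditional probability at least $2^{-2n^2}$, and it suffices to bound the expected number of retained points of excess at least $\tau$.

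The frame of a retained point $z$ restricts to a frame with respect to $\mathcal{L}(R')$, with the same boxes $B_\xi(z)$. Hence the retained points form a sparse sequence for $\mathcal{L}(R')$. Each of them lies in $B_\eta(z')$ for some $z'\in Z(R')$, and by Corollary \ref{cor:pack} each $z'$ accounts for $O(1)$ of them.

Let $z\in B_\eta(z')$ be retained, with $\ex(z)\geq\tau$. Three applications of Corollary \ref{cor:engulf} in $\mathcal{L}(R')$ give
\[
B_\eta(z')\subseteq B_{K\eta}(z)\subseteq B_{K^2\eta}(z')\subseteq B_{K^3\eta}(z)=B_{\eta_0}(z).
\]
By the second inclusion, at least $\tau N/r$ of the $\ell_j$ cross $B_{K^2\eta}(z')$. By the third inclusion and Lemma \ref{lem:box} for $\mathcal{L}(R)$, none of them has its index in $R''$.

The box $B_{K^2\eta}(z')$ depends only on $R'$. So, given $R'$ and $z'$, the probability of this event is at most $(1-r/N)^{\tau N/r}\leq e^{-\tau}$. Finally, $\mathbb{E}|Z(R')|=O(r^m)$, as $|R'|$ is binomial with mean $r\geq1$.
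\end{proof}

\begin{theorem}\label{thm:cutting}
For all $m,D\geq1$ there is $c=c(F,H,m,D)$ such that the following holds. Given $r\geq1$ and polynomials $f_1,\ldots,f_N\in F[x_1,\ldots,x_m]$ of degree at most $D$, there is a partition of $F^m$ into at most $cr^m$ sets, each of which is $(c,D)$-simple and is crossed by at most $N/r$ of the $f_j$.
\end{theorem}

\begin{proof}
Call a partition into $(O(1),D)$-simple sets, each crossed by at most $N/s$ of the polynomials, a \emph{$1/s$-cutting}.

\smallskip
\noindent\emph{Step 1: for every $s\geq1$ there is a $1/s$-cutting of size $O(s^{m+1})$.}

Let $\tau=C_2\log(2s)$ and $\rho=s\tau$. Choose the constant $C_2$ so large that $\tau\geq1$ and $C_1\rho^me^{-\tau}\leq\frac13$ for all $s\geq1$. Note that $\rho^m=O(s^{m+1})$. If $\rho>N$, Theorem \ref{thm:main} suffices. Otherwise apply Lemma \ref{lem:decay} with $\rho$ in place of $r$, for the thresholds $0$ and $\tau$. By Markov's inequality, there is $R$ such that $|Z(R)|\leq3C_1\rho^m$ and every excess is less than $\tau$. The sets from Proposition \ref{prop:disjoint}, pulled back by $\phi$, are then crossed by at most $\tau N/\rho=N/s$ polynomials each.

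\smallskip
\noindent\emph{Step 2: a $1/r$-cutting of size $O(r^m)$.}

Again we may assume that $r\leq N$. By Lemma \ref{lem:decay},
\[
\mathbb{E}\sum_{z\in Z(R)}(1+\ex(z))^{m+1}\leq\sum_{i\geq0}(i+2)^{m+1}C_1r^me^{-i}=O(r^m).
\]
Fix $R$ for which the sum is $O(r^m)$. Let $\Delta_z$, $z\in Z(R)$, be the sets from Proposition \ref{prop:disjoint}, pulled back by $\phi$. At most $\ex(z)N/r$ of the polynomials cross $\Delta_z$. Apply Step 1 to these polynomials with $s=1+\ex(z)$, and intersect the resulting sets with $\Delta_z$. The intersections are $(O(1),D)$-simple, and each is crossed by at most $N/r$ polynomials. In total there are $O(r^m)$ of them.
\end{proof}

For $r\leq N$, the grid in Remark \ref{rem:sharp} shows that $r^m$ is optimal, since a set crossed by at most $N/r$ of its polynomials contains at most $(N/r)^m$ grid points.

\medskip
We turn to the $p$-adics. The \emph{dual shatter function} $\pi^*_{\mathcal F}(N)$ of a family of sets $\mathcal F$ is the largest number of non-empty atoms in a Boolean algebra generated by $N$ of its members. The \emph{dual VC-density} of $\mathcal F$ is the infimum of all $\gamma>0$ with $\pi^*_{\mathcal F}(N)=O(N^\gamma)$. The \emph{VC-density} of $\mathcal F$ is obtained by exchanging the roles of points and sets.

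\begin{fact}[\cite{Mac,PR}]\label{fac:qe}
Let $F$ be a finite extension of $\mathbb{Q}_p$. Every subset of $F^s$ definable with parameters in the field $F$ is a finite Boolean combination of sets of the form $\{x:g(x)\text{ is a $k$th power in }F\}$, where $g$ is a polynomial over $F$ and $k\geq1$.
\end{fact}

\begin{theorem}\label{thm:vc}
Let $F$ be a finite extension of $\mathbb{Q}_p$, and let $W\subseteq F^m\times F^l$ be definable. Then the family $\mathcal F$ of the fibers $W_b\subseteq F^m$, $b\in F^l$, satisfies $\pi^*_{\mathcal F}(N)=O_W(N^m)$. In particular, $\mathcal F$ has dual VC-density at most $m$ and VC-density at most $l$.
\end{theorem}

\begin{proof}
Write $W$ as in Fact \ref{fac:qe}, using polynomials $g_1(x,y),\ldots,g_s(x,y)$. Let $k$ be a common multiple of the exponents involved, and let $H$ be the group of non-zero $k$th powers. Whether $x\in W_b$ depends only on the signs of the $g_i(x,b)$. Given $b_1,\ldots,b_N$, apply Theorem \ref{thm:main} to the $sN$ polynomials $g_i(x,b_j)$. Each of the resulting $O_W(N^m)$ sets is contained in an atom. The bound on the VC-density follows by exchanging $x$ and $y$.
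\end{proof}

Affine hyperplanes show that these bounds cannot be lowered. In the notation of \cite{ADHMS}, the theory of $F$ therefore has $\operatorname{vc}(m)=m$ for all $m$.

Recall that $\mathcal F$ has \emph{fractional Helly number at most $k$} if for every $\alpha>0$ there is $\beta>0$ with the following property. Whenever at least $\alpha\binom Nk$ of the $k$-element subfamilies of a list of $N\geq k$ members of $\mathcal F$ have a common point, some $\beta N$ of the members do. By a theorem of Matou\v{s}ek \cite[Theorem 2]{Mat}, this holds if $\pi^*_{\mathcal F}(N)=o(N^k)$. So the bound for convex sets in \cite[Theorem 4.14]{CM} is shared by all $p$-adic semialgebraic families.

\begin{cor}\label{cor:helly}
Let $F$ be a finite extension of $\mathbb{Q}_p$. Every definable family of subsets of $F^m$ has fractional Helly number at most $m+1$.
\end{cor}

Finally, the classical cutting proof of the Szemer\'edi--Trotter theorem now works over any local field. The following bound is known in characteristic zero (see \cite{Toth,Zahl} for $\mathbb{C}$). For $\mathbb{F}_q((t))$, incidence bounds with a power saving were obtained by Bays and Martin \cite{BM}.

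\begin{cor}\label{cor:st}
For any local field $F$, there are $O_F(N^{4/3})$ incidences between $N$ points and $N$ lines in $F^2$.
\end{cor}

\begin{proof}
Two points lie on at most one line. Hence $P$ points and $M$ lines have at most $M+\min\{P^2,P\sqrt M\}$ incidences. Apply Theorem \ref{thm:cutting} to the equations of the lines, with $H=F^\times$ and $r=N^{1/3}$. We get $O(N^{2/3})$ pieces.

The points that are alone in their piece contribute $O(N^{4/3})$ incidences. A piece with $P\geq2$ of the points is contained in at most one line, and is met by at most $N^{2/3}$ other lines. So it contributes at most $P+N^{2/3}+PN^{1/3}$ incidences. Summing over the pieces gives the result.
\end{proof}

\section{Final remarks and questions}\label{sec:final}

\subsection{Related constructions}
The $\omega_J(y)$ are the Pl\"ucker coordinates of the space spanned by the columns of the matrix $(\beta_{ja}(y))$. The same map appears in Kapranov's compactification of the complement of a hyperplane arrangement \cite{Kap}. Over a non-archimedean field, the maximal bases at $y$ describe a face of a tropical linear space \cite{Spe}, and our boxes can be thought of as pieces of such faces that also make sense over $\mathbb{R}$. Informally, a piece may be arbitrarily long on the logarithmic scale, but in these coordinates it has bounded size, while the map has degree $O(N)$.

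\subsection{Scope of the results}
Our cells are not the prisms of the vertical decomposition of \cite{CEGS}, and we say nothing about the size of that particular decomposition. We do not claim that the cells form a cell complex, or that they are selected by a definable rule as in the distal cell decompositions of \cite{CGS,And}. The dependence of the constants on $F$ cannot be removed from Theorem \ref{thm:cutting}: the plane $\mathbb{F}_q^2\subseteq\mathbb{F}_q((t))^2$ has $q^2$ points and $q^2$ non-vertical lines with $q^3$ incidences.

\subsection{Some questions}
The size of our decomposition matches the worst-case complexity of a whole arrangement. One would also like to decompose a part of it economically.

\begin{problem}
Can the region below the graphs of $N$ real polynomials of bounded degree in $m-1$ variables be partitioned into $O(N^{m-1+\varepsilon})$ cells of bounded complexity?
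\end{problem}

The proof of Theorem \ref{thm:count} uses that products of many functions from the family span a space of small dimension. This is not available for analytic functions.

\begin{problem}
Do Theorems \ref{thm:cutting} and \ref{thm:vc} extend to subanalytic families over $\mathbb{Q}_p$? Does Theorem \ref{thm:cutting} extend to families definable in o-minimal expansions of $\mathbb{R}$?
\end{problem}

\end{document}
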